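\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathbf P}
\newcommand{\e}{\mathbf E}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Local asymptotics of random walks on connected Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
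We study the convolution powers of a continuous, compactly supported density on an arbitrary connected Lie group. On every group of Varopoulos' class NB, amenable or not, we prove a local limit theorem without any symmetry or centering assumption. On all other groups we find, for symmetric walks, the exact constant in the stretched exponential correction.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

This paper deals with the local limit problem on Lie groups. Take a connected Lie group $G$ and a probability density $\phi$ on $G$, and let $\phi_n$ be the density of a product of $n$ independent samples. How does $\phi_n(g)$ behave for fixed $g$ and large $n$? Varopoulos divided connected Lie groups into two classes, NB and B, and estimated $\phi_n$ from both sides in each class when the walk is symmetric. We replace these estimates by limits. In the class NB we prove that
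\[
\phi_n(g)\sim\Phi(g)\,\rho^n n^{-\nu},
\]
also for non-symmetric walks. In the class B we prove, for symmetric walks, that $\phi_n(g)=\rho^n\exp(-(\beta+o(1))n^{1/3})$, and we give a variational formula for $\beta$.

\subsubsection*{Local limit theorems on Lie groups}
The problem is surveyed in \cite{Br,BeBr}. It has been solved for several families of groups, each with its own method. Bougerol \cite{Bo81} treats semisimple groups with finite center, and Alexopoulos \cite{Al} treats centered densities on groups of polynomial growth. On nilpotent groups, Hough \cite{Ho} and B\'enard and Breuillard \cite{BeBr} remove the density assumption. For solvable groups of exponential growth, Bougerol \cite{Bo83} handles special walks on Iwasawa groups, and Le Page and Peign\'e \cite{LP97,LP99} handle $\R_+^*\ltimes\R^d$ and its products with vector groups.

On general connected Lie groups, the sharpest results known to us are those of Varopoulos \cite{Va96,Va99}; see the introduction of \cite{Va21}. For symmetric walks, $\rho^{-n}\phi_n(e)$ lies between two multiples of a power $n^{-\nu}$ in the class NB, and between $c_1\exp(-C_1n^{1/3})$ and $C_2\exp(-c_2n^{1/3})$ in the class B. He also discovered that $\nu$ is governed by the exit time from a cone. To our knowledge, no general local limit theorem was available for groups such as the full affine group of $\R^2$, in which a non-compact semisimple group acts on a radical of exponential growth. Exact constants in front of $n^{1/3}$ are known for lamplighter groups \cite{PS,Re}, where the problem reduces to the range of a random walk \cite{DV}.

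\subsubsection*{Roots and the two classes of groups}
Let $\mathfrak g=\mathfrak r\oplus\mathfrak s$ be a Levi decomposition of the Lie algebra of $G$. Let $\mathfrak s=\mathfrak k\oplus\mathfrak a\oplus\mathfrak u$ be an Iwasawa decomposition, with the compact factors included in $\mathfrak k$. Denote by $Q$ and $G_{\mathfrak s}$ the analytic subgroups with Lie algebras $\fq=\mathfrak r\oplus\mathfrak a\oplus\mathfrak u$ and $\mathfrak s$. Let $Z$ be the intersection of $G_{\mathfrak s}$ with the center of $G$, and put $H=QZ$. This solvable subgroup is closed and cocompact (Lemma \ref{lem:structure}).

By Lie's theorem, $\Ad(H)$ is triangular on $\fq\otimes\mathbf C$. The logarithms of the moduli of the diagonal entries are called the roots. They belong to the finite-dimensional space $\Hom(H,\R)$ of continuous homomorphisms. Let $\cR$ be the set of non-zero roots. The group $G$ is of \emph{class B} if $0$ lies in the convex hull of $\cR$, and of \emph{class NB} otherwise.

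Fix a Cartan subalgebra of $\fq$ and group its generalized weight spaces according to the real part of the weight. This gives a grading
\[
\fq=\fq_0\oplus\bigoplus_{\alpha\in\cR}\fq_\alpha,\qquad[\fq_\alpha,\fq_{\alpha'}]\subset\fq_{\alpha+\alpha'}.
\]
Let $Q_0$ be the analytic subgroup of $\fq_0$, and put $L=Q_0Z$. The group $L$ has polynomial growth, and we denote its degree of growth by $D$.

\subsubsection*{Assumptions on the walk, spectral radius and cone}
Densities on $G$ refer to a left Haar measure $dg$. We always assume that
\begin{enumerate}[label=($H\arabic*$)]
\item\label{H1} $\phi$ is continuous and compactly supported,
\item\label{H2} the set $\{\phi>0\}$ generates $G$ as a semigroup.
\end{enumerate}
The walk is symmetric if $\phi(g)dg$ is invariant under inversion.

For $\chi\in\Hom(H,\R)$, let $\mathcal C_\chi$ be the space of continuous functions on $G$ such that $f(hg)=e^{\chi(h)}f(g)$ for $h\in H$. Let $\rho(\chi)$ be the spectral radius on $\mathcal C_\chi$ of the operator $Pf(g)=\int f(gx)\phi(x)dx$. We show in Section \ref{sec:reduction} that $\log\rho(\chi)$ has a unique minimizer $\chi_0$, at which its Hessian is positive definite. We put $\rho=\rho(\chi_0)$.

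Choose a basis $s_1,\dots,s_d$ of the span of $\cR$ which is orthonormal for this Hessian. Through the map $s=(s_1,\dots,s_d):H\to\R^d$, the roots become linear forms on $\R^d$. The group is of class NB exactly when the convex cone
\[
K=\{y\in\R^d:\alpha(y)<0\text{ for all }\alpha\in\cR\}
\]
is non-empty. In that case, let $p$ be the degree of homogeneity of the positive harmonic function on $K$ which vanishes on $\partial K$. If $\cR$ is empty, then $K=\R^0$ and $p=0$.

\subsubsection*{Main results}
We begin with the class NB.

\begin{theorem}\label{thm:NB}
Let $G$ be a connected Lie group of class NB, and assume \ref{H1}--\ref{H2}. There is a continuous function $\Phi:G\to(0,\infty)$ such that, uniformly on compact sets,
\[
\lim_{n\to\infty}n^{\nu}\rho^{-n}\phi_n(g)=\Phi(g),\qquad\text{where }\nu=p+\frac D2.
\]
\end{theorem}

The class NB contains the reductive groups, including those with infinite center, and the affine groups $\mathrm{GL}_k^+(\R)\ltimes\R^k$. For $k=2$ one finds $\nu=1+\pi/\theta$, where $\theta$ is the opening of the wedge $K$.

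In the class B, the cone is replaced by a family of polyhedra. For $a=(a_\alpha)\in\R^{\cR}$, put
\[
\Omega_a=\{y\in\R^d:\alpha(y)<a_\alpha\text{ for all }\alpha\in\cR\}.
\]
Let $\lambda(a)$ be the bottom of the Dirichlet spectrum of $-\frac12\sum\partial_i^2$ on $\Omega_a$, with $\lambda(a)=\infty$ if $\Omega_a$ is empty. Let $\fe_t(a)$ be the span of the brackets $[\fq_{\alpha_1},[\fq_{\alpha_2},\dots,\fq_{\alpha_k}]]$ with $k\ge1$, $\alpha_i\in\cR$ and $a_{\alpha_1}+\dots+a_{\alpha_k}\ge t$. Define
\[
W(a)=\int_0^\infty\dim\fe_t(a)\,dt,\qquad\beta=\inf_{a}\{\lambda(a)+W(a)\}.
\]

\begin{theorem}\label{thm:B}
Let $G$ be a connected Lie group of class B without non-trivial central torus, and assume \ref{H1}--\ref{H2}. Then $0<\beta<\infty$, and for every $g\in G$,
\[
\limsup_{n\to\infty}n^{-1/3}\log\bigl(\rho^{-n}\phi_n(g)\bigr)\le-\beta.
\]
If the walk is symmetric, the limit exists and equals $-\beta$.
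\end{theorem}

The condition on the center is no restriction. The quotient of $G$ by its maximal central torus satisfies it, and by \eqref{eq:harnack} below, passing to this quotient does not change the logarithmic asymptotics. Thus the two theorems cover every connected Lie group. As an example, $\mathrm{SL}_2(\R)\ltimes\R^2$ has roots $\pm\alpha$ and $2\alpha$. The least value of $W$ for an interval $\Omega_a$ of length $l$ is $2|\alpha|l$, so that $\beta=\frac32(2\pi|\alpha|)^{2/3}$.

\subsubsection*{Towards an equivalent in the class B}
Theorem \ref{thm:B} concerns the logarithm only. We do not obtain the terms of lower order, nor the matching lower bound for non-symmetric walks.

\subsubsection*{Methods of proof}
The proof of Theorem \ref{thm:NB} resembles the scheme used by Duraj, Raschel, Tarrago and Wachtel \cite{DRTW} for the Green function of a lattice walk in a convex cone, which builds on \cite{DW15}. The Green series is divided into a diffusive window and a negligible remainder. In the window, the path is cut in the middle and its second half is reversed, so that each end contributes a harmonic function. Near the boundary, the cone is compared with a supporting half-space; we borrow this comparison, combined with time reversal, in Lemma \ref{lem:repulsion}.

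We work with a space-time Green measure on $H$. The use of $Q$ and of its roots is due to Varopoulos. We pass from $G$ to $H$ by the splitting technique of \cite{AN,Nu}, in the spirit of the discretization in \cite{LS}. An energy estimate for the killed walk replaces the lattice local limit theorem used in \cite{DRTW}. Theorem \ref{thm:B} uses the same reduction. It follows the Donsker--Varadhan balance between an eigenvalue and a volume, and the main work is to count the volume created by commutators.

\subsubsection*{Organization of the paper}
\begin{itemize}
\item Section \ref{sec:reduction}: reduction to a centered walk on $H$.
\item Section \ref{sec:cone}: local limit theorem in a cone on groups of polynomial growth.
\item Section \ref{sec:NB}: proof of Theorem \ref{thm:NB}.
\item Section \ref{sec:B}: proof of Theorem \ref{thm:B}.
\item Section \ref{sec:survival}: survival estimates and integral limit theorems used in Section \ref{sec:cone}.
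\end{itemize}
The positive constants $c,C$ may change from line to line. On a group, $|\cdot|$ is the word length for a compact symmetric generating neighborhood of $e$. For $y\in\R^d$ we write $\langle y\rangle=1+|y|$ and $\hgt(y)=\max_{\alpha\in\cR}\alpha(y)$.

\section{Reduction to a solvable subgroup}\label{sec:reduction}

\subsubsection*{Structure of $H$}
Let $\fe$ be the subalgebra generated by the spaces $\fq_\alpha$, $\alpha\in\cR$, and let $E$ be its analytic subgroup. Then $\fe$ is an ideal of $\fq$ contained in $[\fq,\fq]$. Hence $\Ad(E)$ is unipotent, and therefore closed and simply connected.

\begin{lemma}\label{lem:structure}
\begin{enumerate}[label=($\alph*$)]
\item $H$ is closed and cocompact in $G$.
\item For $\ell\in L$ and $\alpha\in\cR\cup\{0\}$,
\begin{equation}\label{eq:Ad}
\|\Ad(\ell)^{\pm1}|_{\fq_\alpha}\|\le C(1+|\ell|)^Ce^{\pm\alpha(\ell)}.
\end{equation}
\item $L$ is closed and has polynomial growth, $H=EL$, and $E\cap L=\exp(\fe\cap\fq_0)$.
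\item Under the assumptions of either theorem, $E$ is closed and simply connected. In the class NB, $H=E\rtimes L$.
\end{enumerate}
\end{lemma}

\begin{proof}
($a$) Map $G$ onto the adjoint group of $\mathfrak s$. The preimage of $\exp\mathfrak a\exp\mathfrak u$ is closed and cocompact. It has identity component $Q$, and it is the product of $Q$ and the center of $G_{\mathfrak s}$. The linear semisimple group $\Ad(G_{\mathfrak s})$ has finite center, so $H$ is open and of finite index in this preimage.

($b$) On $\fq_\alpha\otimes\mathbf C$, the matrices $e^{-\alpha(\ell)}\Ad(\ell)$ are triangular with diagonal entries of modulus one. A product of $k$ such matrices from a bounded set has norm $O(k^{\dim\fq})$.

($c$) We have $H=EL$ because $\fq=\fe+\fq_0$. If $x\in\fe$ and $\exp x$ normalizes $\fq_0$, then so does $\exp tx$ for all $t$, since $\Ad(\exp tx)$ is polynomial in $t$. This forces $x\in\fq_0$. It follows that $E\cap L=\exp(\fe\cap\fq_0)$ and that $L$ is the normalizer of $\fq_0$ in $H$, hence closed. The eigenvalues of $\Ad(Q_0)$ on $\fq_0$ have modulus one, so $Q_0$ has polynomial growth \cite{Gu}. Finally, $L$ is a quotient of $Q_0\times Z$, and $Z$ is finitely generated and abelian.

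($d$) In the class NB no non-empty sum of elements of $\cR$ vanishes, so $\fe\cap\fq_0=0$. Then $E\to\Ad(E)$ is a covering, hence an isomorphism, and the claims follow. If $G$ has no central torus, the identity component of $\Ad^{-1}(\Ad E)$ is a central extension of $\Ad(E)$ by a vector group. It is thus nilpotent and simply connected, and its analytic subgroups are closed and simply connected.
\end{proof}

We identify $E$ with $\fe$ by the exponential map. The Campbell--Hausdorff formula gives
\begin{equation}\label{eq:BCH}
\|x_1\cdots x_k\|\le Ct(1+t)^C\quad\text{with }t=\sum\|x_i\|,\qquad\|xx'x^{-1}\|\le C(1+\|x\|)^C\|x'\|.
\end{equation}
Here $C$ depends only on $\dim\fe$ and on a bound for the structure constants. Consequently, each $h\in H$ can be written, in a Borel way, as
\begin{equation}\label{eq:dec}
h=\ell x,\qquad\ell\in L,\quad x\in E,\quad|\ell|\le C|h|,\quad\|x\|\le e^{C|h|}.
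\end{equation}

Fix a small submanifold $\Sigma\ni e$ such that $H\times\Sigma\to G$ is a diffeomorphism onto an open set. Finitely many right translates of $H\Sigma$ cover $G$. This yields a Borel map $\pi:G\to H$ and a compact neighborhood $\cO$ of $e$ such that
\[
\pi(hg)=h\pi(g),\qquad g\in\pi(g)\cO,\qquad\pi=e\text{ on }\Sigma.
\]

\subsubsection*{Passing to a convolution power}
By \ref{H2}, some $\phi_k$ is positive near $e$. As $G$ is connected, $\phi_n$ is then positive on any given compact set for all large $n$. In particular, for $g,g'$ in a compact set and each large $k$,
\begin{equation}\label{eq:harnack}
\phi_n(g')\le C_k\,\phi_{n+k}(g),\qquad n\ge1.
\end{equation}
Replacing $\phi$ by $\phi_k$ multiplies $\log\rho(\chi)$ by $k$ and $\beta$ by $k^{1/3}$, and leaves $\nu$ unchanged. By \eqref{eq:harnack}, it suffices to prove Theorem \ref{thm:B} at $g=e$ along the multiples of one integer.

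For Theorem \ref{thm:NB}, it suffices to show that, for every large $k$, the measures $n^\nu\rho^{-n}\phi_n\,dg$ converge vaguely along $k\mathbf N$ to a non-zero Radon measure. Indeed, convolving with $\phi_1,\dots,\phi_k$ then gives locally uniform convergence of the densities along each residue class modulo $k$. The same holds modulo $k+1$, so all these limits equal one function $\Phi\ne0$. The identities $\Phi*\phi_j=\rho^j\Phi$ show that $\Phi>0$.

\subsubsection*{Change of measure}
The space $\mathcal C_\chi$, normed by the supremum on $\cO$, contains the positive function $P(e^{\chi\circ\pi})$. The operator $P$ is compact on it, and its large powers are strictly positive. By the Krein--Rutman theorem there is $f_\chi>0$ in $\mathcal C_\chi$ with $Pf_\chi=\rho(\chi)f_\chi$ and $f_\chi(e)=1$. Since $f_\chi\asymp e^{\chi\circ\pi}$, we have $\rho(\chi)=\lim(\int e^{\chi\circ\pi}\phi_n)^{1/n}$. Hence $\log\rho(\chi)$ is convex.

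Given $h\in H$, choose $n$ with $\phi_n\ge c$ on $\cO^{-1}h\cO$. Integrating $P^nf_\chi$ over $\cO$ gives $\rho(\chi)^n\ge c\vol(\cO)e^{\chi(h)}$. Using finitely many $h$, we see that $\rho(\chi)\to\infty$ as $\chi\to\infty$. So a minimizer $\chi_0$ exists.

From now on $(g_n)$ is the Markov chain with kernel
\[
\hat P(g,dg')=\rho^{-1}\phi(g^{-1}g')\frac{f_{\chi_0}(g')}{f_{\chi_0}(g)}\,dg'.
\]
This kernel is invariant under left translation by $H$. If $g_0=e$, then $g_n$ has density $\rho^{-n}\phi_nf_{\chi_0}$.

\subsubsection*{Regeneration}
Take three independent bounded random elements:
\begin{itemize}
\item $v$, uniform on the unit ball of $L$;
\item $b=b_0\prod_{\alpha\in\cR}b_\alpha$, with independent factors, where $b_0$ is uniform on the unit ball of $\fe$ and $b_\alpha$ on that of $\fq_\alpha$;
\item $\sigma$, with a smooth compactly supported density on $\Sigma$.
\end{itemize}
Then $vb\sigma$ has a bounded, compactly supported density on $G$. After replacing $\phi$ by any large convolution power, there is an integer $\bar t\ge2$ such that
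\[
\hat P(g,\cdot)\ge\bar t^{-1}\pr(\pi(g)vb\sigma\in\cdot),\qquad g\in G.
\]
We realize the chain as follows. At each step, with probability $1/\bar t$, it \emph{regenerates}: it jumps from $g$ to $\pi(g)vb\sigma$, using new copies of $v,b,\sigma$. Otherwise it moves according to the residual kernel, which is $H$-invariant and has bounded jumps.

Let $T_0,T_0+T_1,\dots$ be the regeneration times, and write the positions at these times as $\xi_0\xi_1\cdots\xi_m\sigma_m$ with $\xi_k\in H$. By invariance, the pairs $(\xi_k,T_k)_{k\ge1}$ are i.i.d.\ and independent of $(\xi_0,T_0)$. The $T_k$ are geometric with mean $\bar t$. Moreover $\xi_k=h_kv_kb_k$, where $(h_k,T_k)$, $v_k$, $b_k$ are independent, $|h_k|\le CT_k$, and $h_k=e$ if $T_k=1$. Applying \eqref{eq:dec} to $h_k$, we get
\[
\xi_k=\ell_kx_k,\qquad x_k=x'_kb_k,\qquad|\ell_k|\le CT_k,\qquad\|x_k\|+\|x_k'\|\le e^{CT_k}.
\]
The $b_k$ are independent of the $\sigma$-field $\mathcal G$ generated by all $(\ell_k,x_k',T_k)$. Put $\bar\ell_k=\ell_1\cdots\ell_k$ and $S_k=s(\bar\ell_k)$. Then
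\begin{equation}\label{eq:product}
\Pi_m:=\xi_1\cdots\xi_m=u_1\cdots u_m\,\bar\ell_m,\qquad u_k=\Ad(\bar\ell_k)x_k.
\end{equation}
Our main object is the space-time Green measure
\begin{equation}\label{eq:U}
U_n=\sum_{m=0}^n\pr(\Pi_m\in\cdot\,,\ T_1+\dots+T_m=n).
\end{equation}

Put $\Lambda(\chi)=\log(\rho(\chi_0+\chi)/\rho)$. The process $e^{-n\Lambda(\chi)}(f_{\chi_0+\chi}/f_{\chi_0})(g_n)$ is a martingale. Start it from $\sigma$ and stop it at the first regeneration. For small $\chi$, dominated convergence applies and gives
\[
\e\bigl[e^{\chi(\xi_1)-\Lambda(\chi)T_1}\bigr]=1.
\]
By the implicit function theorem, $\Lambda$ is analytic near its minimum $0$. Differentiating twice, we obtain
\begin{equation}\label{eq:centered}
\e\,\chi(\xi_1)=0,\qquad\e\,\chi(\xi_1)^2=\bar t\,\Lambda''(0)(\chi,\chi),\qquad\chi\in\Hom(H,\R).
\end{equation}
Any $\chi$ vanishes on $E$, so $\chi(v)$ is non-constant when $\chi\ne0$. Thus the Hessian is positive definite and $\chi_0$ is unique. The walk $(S_k)$ is centered, with covariance matrix $\bar t\,I$.

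The following lemma explains why cones and polyhedra appear.

\begin{lemma}\label{lem:conc}
Let $B\subset H$ be compact, and let $R\ge1$ bound the norm on $E\cap BB^{-1}$. If $t>0$ and $\hgt(S_k)\ge t$ for some $k\le m$, then $\pr(\Pi_m\in B\mid\mathcal G)\le CRe^{-ct}$.
\end{lemma}

\begin{proof}
Each element of $\cR$ is a sum of at most $\dim\fe$ roots occurring in $\fe/[\fe,\fe]$. Hence $\Ad(\bar\ell_k)$ has norm at least $e^{ct}$ on this quotient. Fix all $b_i$ with $i\ne k$, and write $\Pi_m=hb_kh'$ with $h\in E\bar\ell_k$. If two values $b,b'$ of $b_k$ both give $\Pi_m\in B$, then $hbb'^{-1}h^{-1}\in E\cap BB^{-1}$. So the projection of $b_k$ to $\fe/[\fe,\fe]$ must lie in a slab of width $CRe^{-ct}$. This projection has a bounded density with compact support.
\end{proof}

\section{Local asymptotics in a cone: groups of polynomial growth}\label{sec:cone}

In this section $\Gamma$ is a compactly generated Lie group of polynomial growth of degree $\Delta\ge1$; such a group is unimodular. We are given a continuous homomorphism $s:\Gamma\to\R^d$ and a non-empty cone $K$ as in the introduction. Let $Y_k=\zeta_1\cdots\zeta_k$ be a random walk on $\Gamma$, and put $S_k=s(Y_k)$. We assume that
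\begin{enumerate}[label=($W\arabic*$)]
\item\label{W1} $\zeta_1$ has a bounded density $q$, and $|\zeta_1|$ has an exponential moment;
\item\label{W2} $\e\,\chi(\zeta_1)=0$ for all $\chi\in\Hom(\Gamma,\R)$;
\item\label{W3} the support of $\zeta_2\zeta_1^{-1}$ generates $\Gamma$;
\item\label{W4} the covariance of $S_1$ is a positive multiple of $I$, and $\pr(\pm S_1\in K)>0$.
\end{enumerate}
For $y\in K$ let $\tau_y=\inf\{k\ge1:y+S_k\notin K\}$. Let $q_k$ be the density of $Y_k$, and $q_k^y$ its density on the event $\{\tau_y>k\}$. Both are defined at every point by integration over paths. A prime refers to the reversed walk, whose increments have the law of $\zeta_1^{-1}$. Reversing the last $m-k$ steps gives
\begin{equation}\label{eq:reversal}
q_m^y(w)=\int q_k^y(u)\,q'^{\,y'}_{m-k}(w^{-1}u)\,du,\qquad y'=y+s(w)\in K.
\end{equation}

\subsubsection*{Diffusive coordinates}
By Losert's theorem \cite[Thm~2]{Lo}, there is a proper homomorphism $w\mapsto(x(w),\kappa(w))$ from $\Gamma$ to a group $N\rtimes M$, with cocompact image. Here $N$ is nilpotent and simply connected, $M$ is a compact group of automorphisms of $N$, and $\kappa(\Gamma)$ is dense in $M$. Fix any such homomorphism.

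Identify $N$ with its Lie algebra. Choose $M$-invariant complements $\fm_1,\fm_2,\dots$ in the lower central series, write $x=\sum x^{(i)}$ accordingly, and put
\[
\delta_tx=\sum t^ix^{(i)},\qquad[x]=\sum\|x^{(i)}\|^{1/i},\qquad\psi_m(w)=\delta_{1/\sqrt m}\,x(w).
\]
The polynomial group laws $x\cdot_mx'=\delta_{1/\sqrt m}(\delta_{\sqrt m}x\cdot\delta_{\sqrt m}x')$ converge to the graded law $x*x'$. We have
\begin{equation}\label{eq:psi}
\psi_m(ww')=\psi_m(w)\cdot_m\kappa(w)\psi_m(w'),\qquad1+|w|\asymp1+[x(w)],
\end{equation}
where the second relation is Guivarc'h's estimate \cite{Gu}. Hence, when $\psi_m(w)$ and $\psi_m(w')$ stay bounded,
\begin{equation}\label{eq:close}
|w^{-1}w'|\le C\sqrt m\,\bigl([\psi_m(w)^{-1}*\psi_m(w')]+o(1)\bigr).
\end{equation}

Write $d_mw=m^{-\Delta/2}dw$. \emph{The image of $d_mw$ under $\psi_m$ converges vaguely to a Lebesgue measure $dx$ on $N$.} Indeed, by the quotient integral formula, the Haar measure of $N\rtimes M$ is the image of $dw$ convolved on the right with a finite measure of compact support. Right multiplication by a bounded element changes $\psi_m$ by $o(1)$, locally uniformly.

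The next lemma, which also holds for the reversed walk, is proved in Section \ref{sec:survival}.

\begin{lemma}\label{lem:survival}
Let $y\in K$.
\begin{enumerate}[label=($\alph*$)]
\item $k^{p/2}\pr(\tau_y>k)$ is at most $C\langle y\rangle^p$ and converges to a limit $V(y)>0$.
\item For $r>p\vee1$, we have $\e[|Y_k|^r;\tau_y>k]\le C_r\langle y\rangle^pk^{(r-p)/2}$.
\item There is a probability density $\varpi$ on $N$ such that, for all $y$ and all sequences $\kappa_k\in M$, the law of $\kappa_k\psi_k(Y_k)$ given $\tau_y>k$ converges weakly to $\varpi(x)dx$. Up to a null set, $\{\varpi>0\}$ is the same for the walk and for the reversed walk.
\end{enumerate}
\end{lemma}

\subsubsection*{The local theorem}
\begin{proposition}\label{prop:local}
For $m\ge2$, $y\in K$ and $w\in\Gamma$,
\begin{equation}\label{eq:upper}
q_m^y(w)\le C\langle y\rangle^p\langle y+s(w)\rangle^p\,m^{-p-\Delta/2}\,(1+|w|^2/m)^{-1}.
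\end{equation}
Moreover, there is a continuous function $\gamma\ge0$ on $N$, with $\gamma(0)>0$, having the following property. If $y,y'\in K$, $s(w_m)=y'-y$ and $\psi_m(w_m)\to z$, then
\[
m^{p+\Delta/2}q_m^y(w_m)\to V(y)V'(y')\gamma(z).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: energy and upper bounds.} This step is the classical Nash argument; see \cite{VSC}. For $f\in L^2(\Gamma)$ put $\omega(v)=\|f(\cdot\,v)-f\|_2$, a symmetric subadditive function. Then
\[
\mathcal E(f):=\|f\|_2^2-\|f*q\|_2^2=\tfrac12\e\,\omega(\zeta_2\zeta_1^{-1})^2.
\]
The density of $\zeta_2\zeta_1^{-1}$ is continuous, symmetric and positive at $e$. By \ref{W3}, one of its convolution powers is bounded below on the ball of radius $2$. So the integral of $\omega^2$ over this ball is at most $C\mathcal E(f)$. Averaging $\omega(v)\le\omega(u)+\omega(u^{-1}v)$ over $|u|\le1$ bounds $\omega$ on the unit ball, and therefore
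\begin{equation}\label{eq:poincare}
\|f(\cdot\,v)-f\|_2^2\le C|v|^2\mathcal E(f),\qquad v\in\Gamma.
\end{equation}
Averaging over $|v|\le r$ gives $\|f\|_2^2\le Cr^2\mathcal E(f)+Cr^{-\Delta}\|f\|_1^2$ for $r\ge1$. Thus $t_k=\|q_k\|_2^2$ satisfies $t_k-t_{k+1}\ge ct_k^{1+2/\Delta}$, so $t_k\le Ck^{-\Delta/2}$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:survival}($a$) at time $k/2$,
\begin{equation}\label{eq:sup}
q_k\le Ck^{-\Delta/2},\qquad q_k^y\le C\langle y\rangle^pk^{-(p+\Delta)/2}.
\end{equation}
Take $k=\lfloor m/2\rfloor$ in \eqref{eq:reversal}. One of $|u|$ and $|w^{-1}u|$ is at least $|w|/2$. Integrate the corresponding factor using Lemma \ref{lem:survival}($a$),($b$), and bound the other by \eqref{eq:sup}. This proves \eqref{eq:upper}.

\emph{Step 2: choice of the cutting time.} Killing decreases the $L^2$ norm, so
\[
\mathcal E(q_k^y)\le\|q_k^y\|_2^2-\|q_{k+1}^y\|_2^2.
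\]
Also $\|q_k^y\|_2^2\le C_yk^{-p-\Delta/2}$. Fix $\eps\in(0,1/4)$. For large $m$ there is therefore an integer $k\in[m/2,(1/2+\eps)m]$ with $\mathcal E(q_k^y)\le C_\eps m^{-1-p-\Delta/2}$. With this $k$, put
\[
A_m(u)=m^{(p+\Delta)/2}q_k^y(u),\qquad B_m(u)=m^{(p+\Delta)/2}q'^{\,y'}_{m-k}(w_m^{-1}u).
\]
These functions are uniformly bounded, and $m^{p+\Delta/2}q_m^y(w_m)=\int A_mB_m\,d_mu$. By \eqref{eq:poincare},
\begin{equation}\label{eq:equi}
\int|A_m(uv)-A_m(u)|^2\,d_mu\le C_\eps|v|^2/m.
\end{equation}

Pass to a subsequence along which $k/m\to t$, and put $\varpi_t=t^{-(p+\Delta)/2}\varpi\circ\delta_{1/\sqrt t}$. By Lemma \ref{lem:survival} and \eqref{eq:psi}, the images of $A_m\,d_mu$ and $B_m\,d_mu$ under $\psi_m$ converge weakly. Their limits have the densities
\[
A(x)=V(y)\varpi_t(x),\qquad B(x)=V'(y')\varpi'_{1-t}(z^{-1}*x),
\]
which are bounded because $A_m$ and $B_m$ are.

\emph{Step 3: convergence of the product.} We claim that $\int A_mB_m\,d_mu\to\int AB\,dx$. By tightness we may insert a cutoff $\eta\circ\psi_m$ with $\eta\in C_c(N)$. Let $\theta_\delta\le C\delta^{-\Delta}$ be a continuous probability density supported in $\{[x]\le\delta\}$, and consider
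\[
I_{m,\delta}=\iint A_m(u')B_m(u)\,\eta(\psi_m(u))\,\theta_\delta\bigl(\psi_m(u)^{-1}*\psi_m(u')\bigr)\,d_mu'\,d_mu.
\]
Weak convergence gives $\lim_{\delta\to0}\lim_mI_{m,\delta}=\int AB\eta\,dx$. If $A_m(u')$ is replaced by $A_m(u)$, the integral becomes $\int A_mB_m\,(\eta\circ\psi_m)\,d_mu+o(1)$. By \eqref{eq:close} and \eqref{eq:equi}, for large $m$ this replacement costs at most
\[
C\delta^{-\Delta}\int_{|v|\le C\delta\sqrt m}\int|A_m(uv)-A_m(u)|\,B_m(u)\,d_mu\,d_mv\le C_\eps\delta.
\]
The claim follows.

Every limit point of $m^{p+\Delta/2}q_m^y(w_m)$ is thus equal to
\[
V(y)V'(y')\int\varpi_t(x)\varpi'_{1-t}(z^{-1}*x)\,dx
\]
for some $t\in[1/2,1/2+\eps]$. This integral is continuous in $(t,z)$, because $\varpi$ and $\varpi'$ are in $L^2$. Let $\eps\to0$ and define $\gamma(z)$ as its value at $t=1/2$. Lemma \ref{lem:survival}($c$) gives $\gamma(0)>0$.
\end{proof}

\section{Asymptotics of convolution powers: the class NB}\label{sec:NB}

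\subsubsection*{Sketch of the proof}
By Lemma \ref{lem:conc}, the series \eqref{eq:U} is carried by paths along which $S$ stays in a translate of $K$. Such paths are far from the boundary except near their two ends. So only the first and last factors $u_k$ matter in \eqref{eq:product}, and Proposition \ref{prop:local} applies to the middle of the path.

We use Section \ref{sec:cone} with
\[
\Gamma=L\times\Z,\qquad\zeta_k=(\ell_k,T_k-\bar t),\qquad Y_m=(\bar\ell_m,\Xi_m),\qquad\Delta=D+1.
\]
Condition \ref{W1} holds because of the factor $v_k$, and \ref{W2} follows from \eqref{eq:centered} since $L=H/E$. On $\{T_k=1\}$ we have $\ell_k=v_k$, and $T_k$ also takes the value $2$; this gives \ref{W3}. As $s(Q_0)=\R^d$, we also get \ref{W4}. We embed $\Gamma$ by the product of a Losert homomorphism for $L$ with $\Z\subset\R$, and we write $\gamma(z)$ for $\gamma(0,z)$, $z\in\R$.

\subsubsection*{Paths leaving the cone}
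Choose $y_1\in K$ with $\hgt(y_1)\le-1$, put $y_j=jy_1$, and agree that $\tau_{y_0}=0$. Apply Lemma \ref{lem:conc} and \eqref{eq:upper} on each event $\{\tau_{y_l}\le m<\tau_{y_{l+1}}\}$. For $m\ge2$, $R\ge1$ and $j\ge0$ we obtain
\begin{equation}\label{eq:trunc}
\pr(|\Pi_m|\le R,\ \Xi_m=i,\ \tau_{y_j}\le m)\le\frac{Cm^{-p-\Delta/2}}{1+i^2/m}\sum_{l\ge j}(l+R)^C\min(1,e^{CR-cl}).
\end{equation}
For $j=0$ the sum is at most $CR^C$. For fixed $R$ it tends to $0$ as $j\to\infty$.

\subsubsection*{Repulsion from the boundary}
For an integer $J$ put $k^*=\max(J,\min(k,m-k))$. Let $\mathcal A_J$ be the event that
\[
T_k\le(k^*)^{1/20}\ \text{ for }1\le k\le m,\qquad\hgt(S_k)\le-(k^*)^{1/10}\ \text{ for }J<k\le m-J.
\]

\begin{lemma}\label{lem:repulsion}
Fix $y\in K$ and $R$. There are numbers $\eps_J\to0$ such that, for $m\ge100J$ and all $i$,
\[
\pr(\mathcal A_J^c,\ |\bar\ell_m|\le R,\ \Xi_m=i,\ \tau_y>m)\le\eps_Jm^{-p-\Delta/2}.
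\]
\end{lemma}

\begin{proof}
We omit integer parts. On the event considered, the walk read backwards from time $m$ satisfies $\tau'_{y'}>m$, for some $y'\in K$ depending only on $y$ and $R$.

Let $\mathcal D$ be the event that $\tau_y>3m/4$ and that, for some $k\le m/2+1$,
\[
T_k>\tfrac12(k\vee J)^{1/20},\qquad\text{or}\qquad k\ge J\ \text{ and }\ \hgt(S_k)>-2k^{1/10}.
\]
For large $J$, either $\mathcal D$ or its analogue for the reversed walk occurs. The two cases are treated in the same way. Using \eqref{eq:sup} for the steps between $3m/4$ and $7m/8$, we get
\[
\pr(\mathcal D,\ \tau'_{y'}>m/8,\ |\bar\ell_m|\le R,\ \Xi_m=i)\le Cm^{-(p+\Delta)/2}\pr(\mathcal D).
\]
It remains to show that $\sup_mm^{p/2}\pr(\mathcal D)\to0$ as $J\to\infty$.

By the Markov property at time $k$ and Lemma \ref{lem:survival}($a$), a large value of $T_k$ contributes at most
\[
Cm^{-p/2}\,\e\bigl[\langle S_k\rangle^p;T_k>\tfrac12(k\vee J)^{1/20}\bigr]\le Cm^{-p/2}k^p\exp\bigl(-c(k\vee J)^{1/20}\bigr).
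\]

Next, fix $\alpha\in\cR$ and consider $\mathcal D_k=\{\tau_y>5k/4,\ \alpha(S_k)>-2k^{1/10}\}$. This event implies:
\begin{itemize}
\item $\tau_y>k/2$;
\item $\alpha(S_l-S_k)\le Ck^{1/10}$ for $3k/4\le l\le k$;
\item $\alpha(S_l-S_k)\le Ck^{1/10}$ for $k\le l\le5k/4$;
\item $|\alpha(S_k)|\le Ck^{1/10}$.
\end{itemize}
The first three events are independent. The second and third are survival events on a half-line, and each has probability at most $Ck^{-2/5}$. Given all steps outside $(k/2,3k/4]$, the fourth has probability at most $Ck^{-2/5}$ by the Berry--Esseen bound. Hence $\pr(\mathcal D_k)\le Ck^{-p/2-6/5}$. H\"older's inequality then gives $\e[\langle S_{5k/4}\rangle^p;\mathcal D_k]\le Ck^{-11/10}$, so that
\[
\pr(\mathcal D_k,\ \tau_y>3m/4)\le Cm^{-p/2}k^{-11/10}.
\]
Summing the first bound over $k\ge1$ and the second over $k\ge J$ finishes the proof.
\end{proof}

\subsubsection*{Asymptotics of one term of the series}
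\begin{lemma}\label{lem:term}
There is a non-zero Radon measure $\mu_H$ on $H$ such that, for $F\in C_c(H)$ and integers $i_m$ with $i_m/\sqrt m\to z$,
\[
m^{p+\Delta/2}\,\e[F(\Pi_m);\ \Xi_m=i_m]\to\gamma(z)\mu_H(F).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:trunc} and monotonicity in $j$, it suffices to prove this with the additional restriction $\tau_y>m$, for each fixed $y=y_j$. Choose $R$ such that the projection of the support of $F$ to $L$ lies in the ball of radius $R$.

Work on $\mathcal A_J\cap\{|\bar\ell_m|\le R,\ \tau_y>m\}$ with $J$ large. Counting from the nearer end of the path gives $|\bar\ell_k|\le C(k^*)^2$. By \eqref{eq:Ad},
\[
\|u_k\|\le\exp\bigl(-\tfrac12(k^*)^{1/10}\bigr)\ \text{ if }J<k\le m-J,\qquad\|u_k\|\le\exp(CJ^{1/20})\ \text{ otherwise}.
\]
Deleting $u_{J+1},\dots,u_{m-J}$ from \eqref{eq:product} produces
\[
\widetilde\Pi_m=\xi_1\cdots\xi_J\,(\ell_{J+1}\cdots\ell_{m-J})\,\xi_{m-J+1}\cdots\xi_m.
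\]
By \eqref{eq:BCH}, $\|\Pi_m\widetilde\Pi_m^{-1}\|\le\exp(-cJ^{1/10})$, and $\Pi_m$ lies in a compact set independent of $m$. Now use the uniform continuity of $F$, the bound \eqref{eq:upper} and Lemma \ref{lem:repulsion}. They show that replacing $\Pi_m$ by $\widetilde\Pi_m$ changes the normalized expectation by a quantity which tends to $0$ as $J\to\infty$, uniformly in $m\ge100J$.

Condition on the first $J$ and the last $J$ pairs $(\xi_k,T_k)$. On $\{\tau_y>J\}$, the conditional expectation of $F(\widetilde\Pi_m)\mathbf 1\{\Xi_m=i_m,\tau_y>m\}$ has the form
\[
\int_L\widetilde F(\ell)\,q_{m-2J}^{\,y+S_J}(\ell,i_m-i')\,d\ell.
\]
Here the integer $i'$ and the function $\widetilde F$, which includes the constraints on the last $J$ steps, depend only on the outer pairs. The function $\widetilde F$ is bounded by $\|F\|_\infty$ and supported in a two-sided translate of the ball of radius $R$. By \eqref{eq:upper}, the integral is at most $m^{-p-\Delta/2}$ times a polynomial in the outer $T_k$. Proposition \ref{prop:local} and dominated convergence show that the normalized expectation tends to $\gamma(z)\mu_J(F)$, with $\mu_J(F)$ independent of $z$. Taking $z=0$ shows that $\mu_J(F)$ is a Cauchy sequence in $J$. This proves the convergence.

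Finally, $m^{p+\Delta/2}\pr(|\bar\ell_m|\le1,\ \Xi_m=0,\ \tau_y>m)$ has a positive limit by Proposition \ref{prop:local}. By Lemma \ref{lem:repulsion}, for some $J$ at least half of this mass lies in $\mathcal A_J$, where $\Pi_m$ stays in a compact set. So the limit measure is not zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:NB}]
In \eqref{eq:U}, the constraint on time reads $\Xi_m=n-m\bar t$. The terms with $m\le n/(2\bar t)$ are exponentially small in $n$. Summing \eqref{eq:trunc} with $j=0$ over the other terms gives
\begin{equation}\label{eq:Ubound}
U_n(|h|\le R)\le CR^C(1+n)^{-\nu}.
\end{equation}
It also shows that the terms with $|n-m\bar t|>A\sqrt n$ contribute at most $C_Rn^{-\nu}/A$, up to an exponentially small error. By Lemma \ref{lem:term}, the remaining terms form a Riemann sum of mesh asymptotic to $\bar t/\sqrt m$. Letting $A\to\infty$, we obtain the vague convergence
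\[
n^\nu U_n\to\bar t^{\,\nu-1}\Bigl(\int_\R\gamma(z)\,dz\Bigr)\mu_H\ne0.
\]

Let $\eta_j$ be the law of $g_j$, for the chain started from $\sigma$, restricted to the event that no regeneration has occurred. It has mass $(1-1/\bar t)^j$ and is carried by a ball of radius $C(1+j)$. Start the chain from $e$, and decompose according to the first and last regenerations. For $F\in C_c(G)$,
\[
\e F(g_n)=O(e^{-cn})+\sum_{i+j\le n}\e\Bigl[\iint F(\xi_0hg)\,U_{n-i-j}(dh)\,\eta_j(dg);\ T_0=i\Bigr].
\]
Only elements with $|h|\le C(1+i+j)$ contribute, since $H$ is cocompact and hence undistorted. By \eqref{eq:Ubound}, the term $(i,j)$ is at most $Cn^{-\nu}(1+i+j)^Ce^{-c(i+j)}$. By dominated convergence, the measures $n^\nu\rho^{-n}\phi_nf_{\chi_0}\,dg$ converge vaguely to a non-zero Radon measure. As explained in Section \ref{sec:reduction}, this proves the theorem.
\end{proof}

\section{Asymptotics of convolution powers: the class B}\label{sec:B}

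\subsubsection*{Sketch of the proof}
Put $r=n^{1/3}$. Keeping $S$ in $r\Omega_a$ up to time $n$ costs $e^{-r\lambda(a)}$. Meanwhile the product of the $u_k$ spreads over a box in $E$, and bringing it back to a compact set costs $e^{-rW(a)}$. Commutators fill this box only if the faces of $r\Omega_a$ are approached repeatedly. For the upper bound we find a time interval in which this happens.

Taking $a=(1,\dots,1)$ shows that $\beta<\infty$. A convex relation among the roots places $\Omega_a$ in a slab of width $C\max a_\alpha^+\le CW(a)$. Hence $\lambda(a)\ge cW(a)^{-2}$ and $\beta>0$.

\subsubsection*{Boxes}
Fix a basis $(\mathsf e_i)$ of $\bigoplus_{\alpha\in\cR}\fq_\alpha$ with $\mathsf e_i\in\fq_{\alpha(i)}$. For a word $I=(i_1,\dots,i_k)$, let $\mathsf e_I$ be the iterated bracket and put $a(I)=\sum_la_{\alpha(i_l)}$. Choose words $I_j$, $1\le j\le\dim\fe$, such that for every $t$ the vectors $\mathsf e_{I_j}$ with $w_j:=a(I_j)\ge t$ form a basis of $\fe_t(a)$. Then $W(a)=\sum w_j^+$.

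Let $\cU$ and $\cB$ be the cubes $[-1,1]^{\dim\fe}$ in the bases $(\mathsf e_{I_j})$ and $(e^{rw_j}\mathsf e_{I_j})$. Only finitely many bases $(\mathsf e_{I_j})$ occur, so the constants below do not depend on $a$ or $r$.

Since $[\fe_t(a),\fe_{t'}(a)]\subset\fe_{t+t'}(a)$, the structure constants in the rescaled basis are bounded. By \eqref{eq:BCH} and \eqref{eq:Ad}, for $R\ge2$,
\begin{gather}
\text{a product of $k$ elements of $R\cB$ lies in $(kR)^C\cB$,}\label{eq:box1}\\
\Ad(\ell)\,\cU\subset C(1+|\ell|)^C\cB\quad\text{if }\ell\in L\text{ and }s(\ell)\in r\Omega_a.\label{eq:box2}
\end{gather}
Moreover, uniformly in $c,c'\in E$,
\begin{equation}\label{eq:box3}
\vol\bigl(R\cB\cap c(R\,\cU)c'\bigr)\le R^Ce^{-rW(a)}\vol(\cB).
\end{equation}
To see this, take a basis adapted both to the filtration $(\fe_t(a))$ and to the lower central series. It defines comparable boxes. In its coordinates, the map $x\mapsto c^{-1}xc'^{-1}$ adds to each coordinate a function of the earlier ones. Given the earlier coordinates, the coordinate of weight $w_j$ is thus confined to an interval of length $CR\min(1,e^{rw_j})$. Fubini's theorem gives \eqref{eq:box3}.

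List $\cR$ periodically as $\alpha_1,\alpha_2,\dots$, and put $k_0=|\cR|\dim\fe$.

\begin{lemma}\label{lem:mixing}
Let $R\ge2$ and $J\ge1$. For $j\le Jk_0$, let $c_j\in R\cB$ be deterministic, and let $z_j\in\fq_{\alpha_j}$ be independent, with norms and densities bounded by $R$. Then for all $c,c'\in E$,
\[
\pr\Bigl(c\prod_{j=1}^{Jk_0}\bigl(c_j\cdot(e^{ra_{\alpha_j}}z_j)\bigr)\,c'\in R\,\cU\Bigr)\le R^{-J}+JR^Ce^{-rW(a)},
\]
where $C$ depends only on $\fq$.
\end{lemma}

\begin{proof}
Let $\Psi(z)$ be the product over $j\le k_0$, read in the rescaled basis. It is a polynomial in $z$, in the coordinates of the $c_j$, and in a parameter formed by the structure constants and the coordinates of the vectors $e^{ra_{\alpha(i)}}\mathsf e_i$. This parameter is bounded, and the brackets of these vectors along the words $I_j$ form the standard basis. So it ranges in a compact semialgebraic set of nilpotent Lie algebras with generating families.

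For every parameter in this set and all $c_j$, the map $\Psi$ has full rank somewhere. Indeed, move the $c_j$ to the right, which conjugates the other factors. The Zariski closures of the images of the partial products form an increasing sequence of irreducible varieties. If the dimension does not grow during one period of the roots, the variety is invariant under right multiplication by a conjugate of each generating one-parameter subgroup. These conjugates span the abelianization, so they generate the group, and the variety is the whole group. Thus $\dim\fe$ periods suffice.

The sum of the squares of the coefficients of the maximal minors of $d\Psi$ is therefore positive. A continuous semialgebraic function on a closed semialgebraic set has polynomial growth \cite[Prop.~2.6.2]{BCR}. Applying this to the inverse of that sum, we find that some minor has a coefficient of modulus at least $R^{-C}$. By the sublevel set estimate for polynomials of bounded degree \cite{CW}, this minor has modulus at least $R^{-C'}$ outside an event of probability $1/R$, provided $C'$ is large. Off this event, the area formula and B\'ezout's bound show that $\Psi(z)$ has a density at most $R^C$. In the original coordinates this density is at most $R^C/\vol(\cB)$, and it is carried by $R^C\cB$.

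Split the full product into $J$ independent groups of $k_0$ factors. All groups are exceptional with probability at most $R^{-J}$. On the event that a given group is not exceptional, condition on the other groups and apply \eqref{eq:box3}.
\end{proof}

\subsubsection*{The upper bound}
Start the chain from $\sigma$ and let it regenerate at time $n$. This shows that $\rho^{-n}\phi_n(e)\le CU_n(B)$ for a suitable compact set $B\subset H$. Fix a large $A$ and a small $\eps$. In \eqref{eq:U}, the terms with $m<(1-\eps)n/\bar t$ are exponentially small in $n$. So we have to bound $\pr(\Pi_m\in B)$ for $(1-\eps)n/\bar t\le m\le n$. The constants $c,C$ below do not depend on $A$ or $\eps$.

\emph{Step 1: exceptional paths.} By the geometric tails of the $T_k$ and Lemma \ref{lem:conc}, at the cost of an error $e^{-cAr+o(r)}$ we may assume the following. For all $k\le m$ we have $T_k\le Ar$ and $\hgt(S_k)\le Ar$, and $T_k>\eps r$ for at most $J:=\lceil A/\eps\rceil$ indices. Then $|\bar\ell_k|\le n^2$ for large $n$, and all partial products of the $u_k$ have norm at most $e^{CAr}$.

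By \eqref{eq:BCH}, there is a multiple $A'$ of $\eps$ with the following property. Inserting a bounded number of factors of norm at most $e^{-A'r}$ into $u_1\cdots u_m$ multiplies this product on the left by an element tending to $e$.

\emph{Step 2: homogeneous intervals.} The \emph{type} of an interval $I\subset\{1,\dots,m\}$ is the vector $a$ in which $a_\alpha$ is the least multiple of $\eps$ such that
\[
a_\alpha\ge-A'\qquad\text{and}\qquad ra_\alpha>\max_{k\in I}\alpha(S_k).
\]
There are finitely many types, and $S_k\in r\Omega_a$ for $k\in I$. Split $\{1,\dots,m\}$ into $Jk_0$ nearly equal intervals, split each of these in the same way, and so on. Call an interval \emph{homogeneous} if all its children have the same type as itself.

The average of $\sum_\alpha a_\alpha$ over a generation is bounded and non-increasing. It drops by at least $\eps^2/(Jk_0)$ if a proportion at least $\eps$ of the generation is not homogeneous. Hence, within a number of generations independent of $n$, there is one with at least $J/\eps$ intervals, of which a proportion at least $1-\eps$ is homogeneous. Call an interval of this generation \emph{good} if it is homogeneous and $T_k\le\eps r$ on it. The proportion of good intervals is at least $1-2\eps$.

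The generation, its good intervals and their types are $\mathcal G$-measurable, and take a bounded number of values. Fix these data. Let $I$ be a good interval whose type $a$ minimizes $\lambda(a)$.

\emph{Step 3: cost of confinement.} For Brownian motion, the supremum over starting points of the probability of staying in $\Omega_a$ up to time $t$ is at most $e^{-\lambda(a)t+o(t)}$; see \cite[Sec.~3.1]{Sz}. Apply Donsker's theorem on successive stretches of $tr^2$ steps, with $t$ large. The convergence is uniform in the starting point, because the maxima of the roots along a Brownian path have continuous laws. We get, for each type $a'$ and $l\le n$,
\[
\sup_y\pr(y+S_k\in r\Omega_{a'}\text{ for }0\le k\le l)\le\exp\bigl(-\lambda(a')\,\bar t\,l/r^2+o(r)\bigr).
\]
Multiplying over the good intervals, we see that the fixed data have probability at most $\exp(-(1-3\eps)\lambda(a)r+o(r))$.

\emph{Step 4: cost of returning.} Condition on $\mathcal G$. In the $j$-th child of $I$, let $k_j$ maximize $\alpha_j(S_k)$. If $a_{\alpha_j}>-A'$, then $\alpha_j(S_{k_j})\ge r(a_{\alpha_j}-\eps)$, and we put
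\[
z_j=e^{-ra_{\alpha_j}}\Ad(\bar\ell_{k_j})\,b_{k_j,\alpha_j},
\]
where $b_{k,\alpha}$ is the factor of $b_k$ in $\fq_\alpha$. If $a_{\alpha_j}=-A'$, we take a new uniform point $z_j$ of the unit ball of $\fq_{\alpha_j}$ and insert the factor $e^{-A'r}z_j$ after $u_{k_j}$, as Step 1 allows. Condition also on all other factors of the $b_k$.

By \eqref{eq:Ad}, \eqref{eq:box1} and \eqref{eq:box2}, the resulting product has the form considered in Lemma \ref{lem:mixing}, with $R=e^{C\eps r}$ and $C\ge1$. The event $\Pi_m\in B$ places $u_1\cdots u_m$ in a $\mathcal G$-measurable right translate of the compact set $E\cap BB^{-1}$. So its conditional probability is at most $e^{-Ar}+Je^{C\eps r-rW(a)}$.

Combining the four steps gives
\[
\limsup_{n\to\infty}r^{-1}\log U_n(B)\le-\min\{cA,\ (1-3\eps)\beta-C\eps\}.
\]
Letting $\eps\to0$ and $A\to\infty$ proves the upper bound in Theorem \ref{thm:B}.

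\subsubsection*{The lower bound for symmetric walks}
\emph{Step 1: reduction to a volume estimate.} Let $j_G$ and $j_H$ be the logarithms of the determinants of $\Ad$ on $\mathfrak g$ and on $\fq$. The elements of $\mathcal C_{j_H-j_G}$ are the densities on the compact manifold $H\backslash G$. Integration thus gives a positive $G$-invariant pairing between $\mathcal C_\chi$ and $\mathcal C_{j_H-j_G-\chi}$. For a symmetric walk, $P$ is its own adjoint for this pairing, so $\rho(\chi)=\rho(j_H-j_G-\chi)$. Uniqueness of the minimizer gives $2\chi_0=j_H-j_G$.

Symmetry also gives $\phi_{2n}(e)=\int\phi_n^2e^{-j_G}dg$. The map $\pi$ sends $dg$ to a left Haar measure of $H$, and $f_{\chi_0}^2e^{j_G}\asymp e^{j_H\circ\pi}$. By the Cauchy--Schwarz inequality, for every Borel set $B\subset H$,
\begin{equation}\label{eq:CS}
\pr(\pi(g_n)\in B)^2\le C\rho^{-2n}\phi_{2n}(e)\,\vol_H(B),
\end{equation}
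where $g_0=e$ and $\vol_H$ is a right Haar measure.

\emph{Step 2: a strategy.} Fix $a$, a point $y\in\Omega_a$ and a small $\eps$. Put $m=\lceil(1+\eps)n/\bar t\rceil$. Consider the event that $T_0=1$, that $T_k\le\eps r$ for $k\le m$, that $T_1+\dots+T_m\ge n$, and that
\[
|S_k-(k/r)y|\le\eps r\ \text{ for }k\le r^2,\qquad S_k\in r\Omega_a\ \text{ for }r^2<k\le m.
\]
For large $n$ its probability is at least $\exp(-(1+\eps)(\lambda(a)+3\eps)r)$. Indeed, take a small ball around $y$ and a large $t$. A Brownian motion started in this ball stays in $\Omega_a$ up to time $t$ and ends in the ball with probability at least $e^{-(\lambda(a)+\eps)t}$. Apply Donsker's theorem to the first $r^2$ steps, and then to successive stretches of $tr^2/\bar t$ steps. On each stretch, the condition $T_k\le\eps r$ fails with probability $o(1)$. The condition on the sum of the $T_k$ fails with probability exponentially small in $n$.

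\emph{Step 3: where the walk ends.} Below, $R$ stands for quantities $e^{C\eps r}$. We claim that on this event
\begin{equation}\label{eq:end}
\pi(g_n)\in B:=(R\,\cU)\cdot(R\cB)\cdot\{\ell\in L:|\ell|\le Cn\}.
\end{equation}
The bounded element $\xi_0$ and the unfinished last excursion count as two more steps of length at most $C\eps r$. By \eqref{eq:box1} and \eqref{eq:box2}, the product of the $u_k$ with $k>r^2$ lies in $R\cB$. It remains to treat $k\le r^2$.

Let $\mathsf A_t$ be the automorphism of $E$ acting by $e^{t\alpha(y)}$ on $\fe\cap\fq_\alpha$, for $\alpha\in\cR\cup\{0\}$. Then $u_k=\mathsf A_{k/r}u_k'$ with $\|u'_k\|\le R$. Let $E^-$ and $E^+$ be the subgroups given by the roots with $\alpha(y)\le0$ and $\alpha(y)>0$. In a basis of root vectors adapted to the lower central series, the product map $E^-\times E^+\to E$ is polynomial and unitriangular, hence bijective. Define $x_k^\pm\in E^\pm$ by $x_0^+=e$ and
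\[
(\mathsf A_{-1/r}x_{k-1}^+)\,u_k'=x_k^-x_k^+.
\]
Then
\[
u_1\cdots u_k=\Bigl(\prod_{i\le k}\mathsf A_{i/r}x_i^-\Bigr)\,\mathsf A_{k/r}x_k^+.
\]
At each step, a coordinate of $x^+$ is contracted and then changed by a polynomial in $u_k'$ and in the earlier coordinates. By induction on the coordinates, $\|x_k^\pm\|\le(kR)^C$. Since $\mathsf A_t$ does not expand $E^-$, the first product lies in $R\,\cU$ after enlarging $R$. Since $y\in\Omega_a$, we have $\mathsf A_r\cU\subset\cB$. This proves \eqref{eq:end}.

\emph{Step 4: the volume.} For symmetric compact sets $X,X'\subset E$, the convolution $\mathbf 1_{XX}*\mathbf 1_{X'X'}$ is at least $\vol(X\cap X')$ on $XX'$. Therefore
\[
\vol\bigl((R\,\cU)(R\cB)\bigr)\le R^C\,\frac{\vol(\cU)\vol(\cB)}{\vol(\cU\cap\cB)}\le R^Ce^{rW(a)}.
\]
The ball of radius $Cn$ in $L$ is covered by $n^C$ right translates of the unit ball. A fixed compact subset of $E\cap L$ lies in $C\cB$, because $y\in\Omega_a$ implies $\fe\cap\fq_0\subset\fe_0(a)$. Integrating over $E$ and then over $H/E$, we get $\vol_H(B)\le e^{C\eps r+rW(a)}$.

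Insert this bound and that of Step 2 into \eqref{eq:CS}, and let $\eps\to0$. We obtain
\[
\liminf_{n\to\infty}n^{-1/3}\log\bigl(\rho^{-2n}\phi_{2n}(e)\bigr)\ge-\inf_a\{2\lambda(a)+W(a)\}=-2^{1/3}\beta,
\]
because $\lambda(ta)=t^{-2}\lambda(a)$ and $W(ta)=tW(a)$. Together with \eqref{eq:harnack}, this completes the proof of Theorem \ref{thm:B}.\qed

\section{Survival probability and integral limit theorems}\label{sec:survival}

We return to the setting of Section \ref{sec:cone} and prove Lemma \ref{lem:survival}. We first express $s$ in diffusive coordinates.

\begin{lemma}\label{lem:s}
We have $s(w)=\bar s(x(w))$, where $\bar s$ is an $M$-invariant linear function of $x^{(1)}$.
\end{lemma}

\begin{proof}
Every point of $N$ is a limit of points $\psi_m(w_m)$, and $|s(w)-s(w')|\le C|w^{-1}w'|$. By \eqref{eq:close} and a diagonal argument, there is a continuous function $\bar s$ such that, along a subsequence, $s(w_m)/\sqrt m\to\bar s(x)$ whenever $\psi_m(w_m)\to x$.

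Apply \eqref{eq:psi} to $ww_m$ with $w$ fixed. This shows that $\bar s$ is invariant under $\kappa(\Gamma)$, hence under $M$. Applying it to $w_mw_m'$ then shows that $\bar s$ is a homomorphism of $(N,*)$, hence a linear function of $x^{(1)}$. So $s-\bar s\circ x$ is a homomorphism of $\Gamma$. Along the subsequence its value at $w^{\lfloor\sqrt m\rfloor}$ is $o(\sqrt m)$, so it vanishes.
\end{proof}

The next result is a functional form of the central limit theorems of \cite{CR,Ra}. We include a short proof by correctors.

\begin{lemma}\label{lem:FCLT}
For every sequence $\kappa_m\in M$, the process $\kappa_m\psi_m(Y_{\lfloor mt\rfloor})$ converges in law to a left-invariant diffusion $X(t)$ on $(N,*)$, which does not depend on the sequence. Its generator is $\mathcal L=\frac12\sum_{i\ge1}X_i^2+X_0$, where the $X_i$, $i\ge1$, form a basis of $\fm_1$ and $X_0\in\fm_2$. Moreover, $\e|Y_m|^r\le C_rm^{r/2}$ for all $r>0$.
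\end{lemma}

\begin{proof}
Write $(x,\kappa)$ for the image of $\zeta_1$. The support of $\kappa$ generates a dense subgroup of $M$. So in any finite-dimensional orthogonal representation of $M$, the operator $I-\e\kappa$ is invertible on the orthogonal complement of the invariant vectors.

The invariant component of $x^{(1)}$ is centered by \ref{W2}. Conjugating the embedding by $u\in\fm_1$ adds $u-\kappa u$ to $x^{(1)}$, and changes $\psi_m$ by $o(1)$ locally uniformly. We may therefore assume that $\e x^{(1)}=0$.

View $\mathcal L_0=\frac12\e(x^{(1)})^2+\e x^{(2)}$ as a left-invariant operator on $(N,*)$, and let $\mathcal L$ be its average under $M$. The averaged covariance on $\fm_1$ is non-degenerate. Otherwise $x^{(1)}(\Gamma)$ would lie in a proper invariant subspace, contradicting cocompactness. By the first remark, there is a left-invariant operator $\mathcal L_1$, homogeneous of degree two, with $\mathcal L_0-\mathcal L=\mathcal L_1-\e\,\kappa\mathcal L_1$.

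Let $P_m$ be the transition operator of the chain $(\psi_m(Y_k),\kappa(Y_k))$ on $N\times M$. For $f\in C_c^\infty(N)$, Taylor's formula along one-parameter subgroups gives
\[
m(P_mf-f)(z,\kappa')\to(\kappa'\mathcal L_0)f(z)
\]
uniformly. Hence $f_m(z,\kappa')=f(z)+m^{-1}(\kappa'\mathcal L_1)f(z)$ satisfies $f_m\to f$ and $m(P_mf_m-f_m)\to\mathcal Lf$ uniformly. Since $C_c^\infty(N)$ is a core for $\mathcal L$, the convergence follows from \cite[Thms~1.6.5 and 4.2.12]{EK}.

By tightness and \eqref{eq:psi}, there is $A$ such that $\pr(\max_{k\le m}|Y_k|>A\sqrt m)\le1/2$ for all $m$. The strong Markov property gives
\[
\pr\bigl(|Y_m|>j(A+1)\sqrt m,\ \max_{k\le m}|\zeta_k|\le\sqrt m\bigr)\le2^{-j}.
\]
A step longer than $\sqrt m$ occurs with probability at most $Cme^{-c\sqrt m}$. On that event we use $|Y_m|\le\sum|\zeta_k|$ and the Cauchy--Schwarz inequality. The moment bound follows.
\end{proof}

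\begin{proof}[Proof of Lemma \ref{lem:survival}]
We use the following result of Denisov and Wachtel \cite[Thm~1 and Cor.~2]{DW19}. Consider a centered walk in a convex cone, with scalar covariance and all moments finite. Suppose that, from $y$, it can move arbitrarily far inside a closed subcone of $K$ without leaving $K$. Then $k^{p/2}\pr(\tau_y>k)$ has a positive limit $V(y)$. Moreover, the law of $(y+S_k)/\sqrt k$ given $\tau_y>k$ converges to a law $\varpi_0$, which has a positive density on $K$ and does not depend on $y$. By \ref{W4}, this applies to every $y\in K$. If $d=0$, then $\tau_y=\infty$ and these statements are trivial.

($a$) Fix $y_0\in K$ and let $j=\lceil C\langle y\rangle^2\rceil$ with $C$ large. The quoted result gives $\pr(\tau_{y_0}>j,\ y_0+S_j\in y+K)\ge cj^{-p/2}$. Since $K+K\subset K$,
\[
cj^{-p/2}\,\pr(\tau_y>k)\le\pr(\tau_{y_0}>j+k)\le Ck^{-p/2}.
\]

($b$) Put $t_k=\e[|Y_k|^r;\tau_y>k]^{1/r}$. Minkowski's inequality, part ($a$) and Lemma \ref{lem:FCLT} give
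\[
t_k\le t_{\lfloor k/2\rfloor}+C\langle y\rangle^{p/r}k^{1/2-p/(2r)}.
\]
The last exponent is positive, so iteration proves the bound.

($c$) Let $j=\lfloor\eps k\rfloor$ and $\widetilde Y_k=\kappa_k\kappa(Y_j)\psi_k(Y_j^{-1}Y_k)$. Apply the Markov property at time $j$, the quoted result, and Lemmas \ref{lem:s} and \ref{lem:FCLT}. For bounded continuous $f$, the expectation $\e[f(\widetilde Y_k)\mid\tau_y>k]$ tends to
\[
\eps^{-p/2}\int\e\bigl[f(X(1-\eps));\ \sqrt\eps\,u+\bar s(X(t))\in K\text{ for }t\le1-\eps\bigr]\,\varpi_0(du).
\]
Here the survival event is a continuity set, since $\bar s(X)$ is a Brownian motion and $K$ is polyhedral. The limit depends neither on $y$ nor on $(\kappa_k)$.

By ($b$), $\psi_k(Y_k)$ is tight given $\tau_y>k$, and
\[
\pr(|Y_j|>\delta\sqrt k\mid\tau_y>k)\le C_y\,\delta^{-r}\eps^{(r-p)/2}.
\]
By \eqref{eq:psi}, $\widetilde Y_k$ thus approximates $\kappa_k\psi_k(Y_k)$ in conditional probability as $\eps\to0$, uniformly for large $k$. This proves weak convergence to a law $\varpi$ independent of $y$ and $(\kappa_k)$. It is carried by the connected open set $N_K=\bar s^{-1}(K)$.

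By the Markov property at time $k/2$, $\varpi$ is a mixture of the transition measures at time $1/2$ of $X$ killed on leaving $N_K$. The fields $X_i$, $i\ge1$, generate the Lie algebra. By H\"ormander's theorem \cite{Hor}, these transition measures have smooth densities. By Bony's maximum principle \cite{Bony}, a zero of such a density propagates along the $X_i$, hence to all of $N_K$. This is impossible, since the Brownian motion $\bar s(X)$ stays in $K$ with positive probability. So $\varpi$ is equivalent to Lebesgue measure on $N_K$.

These arguments use \ref{W3} only through the fact that the support of $\zeta_1$ generates $\Gamma$. They therefore apply to the reversed walk as well, with the same set $N_K$.
\end{proof}

\end{document}
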